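\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dive}{div}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Well-posedness by transport noise\\ for the Muskat problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf MSC2020 subject classification:} 60H15, 60H50, 35R60, 76S05.

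\begin{abstract}
We prove that an arbitrarily small incompressible Brownian perturbation of the velocity makes the Muskat problem globally well posed in every smooth bounded domain of $\R^d$, $d\ge2$. One explicit noise works for all viscosity and density contrasts, all measurable uniformly elliptic permeabilities and all initial configurations. It also works for the Buckley--Leverett system. Weak solutions exist and are pathwise unique, with no entropy or Rayleigh--Taylor condition. The main tool is an anomalous regularization estimate that holds up to the boundary. We also settle the Stochastic Muskat Problem of Fedrizzi, Neves and Olivera, in which the noise is constant in space and Darcy's law is averaged. In a bounded domain it has no solution of nonzero mass. On the torus it has exactly one solution, and the fluids stay unmixed.

\medskip\noindent{\bf R\'esum\'e:} Un bruit de transport incompressible et arbitrairement petit rend le probl\`eme de Muskat globalement bien pos\'e dans tout domaine born\'e r\'egulier, quel que soit le contraste de viscosit\'e. Nous r\'esolvons aussi le probl\`eme de Muskat stochastique de Fedrizzi, Neves et Olivera.
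\end{abstract}

\section{Introduction}

The Muskat problem \cite{Mu}, that is the system
\begin{equation}\label{muskat}
\partial_t\theta+v\cdot\nabla\theta=0,\qquad \mu(\theta)K(x)^{-1}v=-\nabla p+\rho(\theta)\mathbf g,\qquad \dive v=0
\end{equation}
in a domain $D$ with impermeable walls, describes two incompressible fluids, such as water and oil, moving through a porous medium. Here $\theta\in[0,1]$ is the fraction of water, $\mu$ the viscosity, $\rho$ the density, $K$ the permeability and $\mathbf g$ the body force.

This problem is ill posed. An interface is unstable when the heavier fluid lies on top, or when the less viscous fluid pushes the other one \cite{ST,SCH}. Bounded weak solutions are not unique, as shown by D.~C\'ordoba, D.~Faraco and F.~Gancedo \cite{CFG} and L.~Sz\'ekelyhidi \cite{Sz} for equal viscosities, and by F.~Mengual \cite{Me} for different ones. Since Darcy's law gives little more than $v\in L^2$, the deterministic theory of the transport equation does not apply.

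\medskip
Noise is known to restore uniqueness for linear transport equations, see \cite{FGP,BFGM}. E.~Fedrizzi, W.~Neves and C.~Olivera \cite{FNO} proved a result of this kind for $L^2_{loc}$ vector fields, with the aim of doing the same for \eqref{muskat}. They added a spatially constant white noise to $v$, replaced the coefficients of Darcy's law by their expectations, and left the resulting Stochastic Muskat Problem open. Without the expectations such a noise cannot help: in a homogeneous medium without walls it is removed by a random translation, as in \cite[Section 6.2]{FGP}.

For nonlinear equations the decisive step was taken by M.~Coghi and M.~Maurelli \cite{CM}. They showed that a spatially rough noise of Kraichnan type dissipates negative Sobolev norms, and deduced uniqueness for the two-dimensional Euler equations with unbounded vorticity. This \emph{anomalous regularization} was developed on $\R^d$ in \cite{GGM,DGP,BG} and on the torus in \cite{Ro,LT}. The closest result to ours is due to L.~Galeati, E.~Luongo and U.~Pappalettera \cite{GLP}. It gives well-posedness for \eqref{muskat} on $\R^2$ when $\mu$ and $K$ are constant, for noises of H\"older exponent $\alpha<1/2$.

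Two features of the Muskat problem are outside the scope of these works. The first is the wall: their estimates use translation invariance of the law of the noise, which an impermeable boundary rules out. The second is the viscosity contrast. In \cite{GLP}, $v$ is a fixed singular integral of $\theta$, whereas in \eqref{muskat} it solves an elliptic equation whose coefficients depend on $\theta$ and are merely measurable.

\medskip
In this paper we overcome both difficulties. We consider
\begin{equation}\label{smuskat}
d\theta+v\cdot\nabla\theta\,dt+\circ\, dW\cdot\nabla\theta=0,
\end{equation}
coupled with Darcy's law \emph{for each realization of the noise}. The field $W$ is an explicit sum of shear waves, cut off near the wall. It is Brownian in time, continuous and divergence free in space, vanishes on $\partial D$, and can be taken as small as we wish in the uniform norm. Our results are the following.
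\begin{itemize}
\item In every smooth bounded domain of $\R^d$, $d\ge2$, the problem has a global, pathwise unique weak solution for every measurable $\theta_0$ with values in $[0,1]$. The solution is Lipschitz in $\theta_0$ for a negative Sobolev norm, and it is the vanishing diffusion limit. The same noise serves for all viscosity contrasts and permeabilities, and for the Buckley--Leverett system without capillarity. This is Theorem \ref{main}, our main result.
\item \emph{Every} square integrable weak solution of a transport equation driven by $W$ satisfies a parabolic estimate up to the boundary (Theorem \ref{reg}). To our knowledge this is the first anomalous regularization estimate in a domain with boundary.
\item The problem of \cite{FNO} has no solution of nonzero mass in a bounded domain (Proposition \ref{nonexist}). On the torus it is globally well posed for all bounded data (Theorem \ref{periodic}).
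\end{itemize}
Two limitations should be stated. The noise in Theorem \ref{main} is very rough: for a given contrast it can be taken H\"older continuous, but only with a small exponent, so we do not recover the range $\alpha<1/2$ of \cite{GLP} in their setting. Moreover, this noise mixes the fluids, so that $\theta$ is a true volume fraction. In Theorem \ref{periodic}, by contrast, the fluids remain separated.

\medskip
We follow \cite{CM} in estimating the difference of two solutions in a negative norm, but replace Fourier analysis by a comparison of scales. The modes of the noise that are finer than a given part of the solution act on it as a Neumann Laplacian. This mechanism underlies the scaling limit of \cite{Ga} and its version in bounded domains \cite{FGL}. All other interactions turn out to be concentrated on a few neighbouring scales. If the amplitudes of the noise decay slowly, the first effect collects so many scales that it beats the second. The viscosity contrast is handled through the H\"older continuity of the pressure, a device familiar from the thermistor problem (see for instance \cite{LY}). It shows that multiplication by $v$ costs strictly less than one derivative, while the noise gains almost one.

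Section \ref{sec:def} introduces the noise and the weak solutions, and Section \ref{sec:reg} proves the regularity estimate. Sections \ref{sec:ex} and \ref{sec:un} give existence and uniqueness for a general nonlocal flux. The Muskat problem is treated in Section \ref{sec:mus}, and the problem of \cite{FNO} in Section \ref{sec:const}. Some computations are deferred to the Appendix.

\section{Definition of weak solutions}\label{sec:def}

Let $D\subset\R^d$, $d\ge2$, be bounded, open and connected, with $C^\infty$ boundary, and fix $T>0$. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the scalar product and the norm of $L^2(D)$. Let $N=-\Delta$ with Neumann conditions, and let $\cH^r$, $r\in\R$, be the Hilbert scale with norms
$$\|u\|_r=\|(1+N)^{r/2}u\|.$$
Thus $\cH^r=H^r(D)$ for $0\le r\le1$, and $\cH^2=\{u\in H^2(D):\partial_{\mathbf n}u=0\}$. For a vector field $G\in L^2(D)$ we define $\dive G\in\cH^{-1}$ by $\langle\dive G,\varphi\rangle=-(G,\nabla\varphi)$, $\varphi\in H^1(D)$. This encodes zero flux through the wall, and $\|\dive G\|_{-1}\le\|G\|$. Vector valued functions are treated componentwise.

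\medskip
Let $\delta(x)={\rm dist}(x,\partial D)$ and $\Sigma_j=\{x\in D:\delta(x)<2^{1-j}\}$. Choose $j_0\ge1$ so that normal coordinates are valid on $\overline{\Sigma_{j_0}}$. Fix a smooth $\chi:\R\to[0,1]$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. For $j\ge j_0$ and $k=(i,i',e)$, where $i\neq i'$ belong to $\{1,\dots,d\}$ and $e\in\{\cos,\sin\}$, set
$$\psi_{jk}=\frac{2^{-j}}{\sqrt{d-1}}\,\chi(2^j\delta)\,e(2^jx_i),\qquad \sigma_{jk}=J_k\nabla\psi_{jk},\qquad J_k\xi=\xi_i\mathbf e_{i'}-\xi_{i'}\mathbf e_i .$$
The fields $\sigma_{jk}\in C_c^\infty(D;\R^d)$ are divergence free, and are shear waves outside $\Sigma_j$. Our noise is
\begin{equation}\label{noise}
W(t,x)=\sum_{j\ge j_0}a_j\sum_k\sigma_{jk}(x)B^{jk}_t,\qquad \sum_ja_j^2<\infty .
\end{equation}
The $B^{jk}$ are independent Brownian motions on a filtered probability space satisfying the usual conditions. The filtration may be larger than the one they generate. Put
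$$L_{jk}=\sigma_{jk}\cdot\nabla,\qquad Q_j=\sum_k\sigma_{jk}\otimes\sigma_{jk},\qquad A_j=\sum_kL_{jk}^2=\dive(Q_j\nabla\,\cdot\,),\qquad E_j=A_j+N .$$
The next lemma, proved in the Appendix, contains all that we use about these fields.

\begin{lemma}\label{fields}
With constants independent of $j$, the following hold.
\begin{enumerate}
\item[(i)] $|\psi_{jk}|\le C2^{-j}$ and $|\nabla^i\sigma_{jk}|\le C2^{ij}$ for $i=0,1,2$. Moreover $L_{jk}u=-\dive(\psi_{jk}J_k\nabla u)$.
\item[(ii)] $Q_j=I$ outside $\Sigma_j$, and for $u\in\cH^2$,
$$\|E_ju\|\le C\big(\|\nabla u\|_{L^2(\Sigma_j)}+\|\nabla^2u\|_{L^2(\Sigma_j)}\big).$$
\item[(iii)] For $h\in H^1(D)$ and $n\ge0$, $\ \|h\|_{L^2(\Sigma_j)}\le C2^{(n-j)/2}(\|h\|+2^{-n}\|\nabla h\|)$.
\end{enumerate}
\end{lemma}

In particular $A=\sum_ja_j^2A_j$ is bounded from $\cH^2$ to $L^2(D)$. In the following hypothesis $C_D$ is the constant of Lemma \ref{onescale} below, which depends only on $D$ and $\chi$.

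\begin{hypothesis}\label{hypW}
Let $\tau_n=\sum_{j>n}a_j^2$. There are $\alpha\in(0,1/2)$, $c>0$ and $l_0\ge j_0$ such that
$$C_D\sum_{j\ge j_0}2^{-|j-n|/8}a_j^2\le\tfrac12\tau_n\qquad\text{and}\qquad\tau_n\ge c\,4^{-\alpha n}\qquad\text{for all }n\ge l_0 .$$
\end{hypothesis}

\begin{remark}\label{examples}
Here are two examples, in which $\eps>0$ is arbitrary.

{\rm(a)} Let $a_j=\eps2^{-\alpha j}$. Then $\tau_n=a_n^2/(4^\alpha-1)$, and for $\alpha\le1/32$ the sum in Hypothesis \ref{hypW} is at most $a_n^2\sum_{i\in\mathbb Z}2^{-|i|/16}$. So the hypothesis holds for all $\alpha$ below some $\alpha_D>0$. This noise is H\"older continuous in space of any order less than $\alpha$.

{\rm(b)} Let $a_j=\eps j^{-2}$. Then $\tau_n\asymp\eps^2n^{-3}$, while the sum is $O(\eps^2n^{-4})$. So the hypothesis holds for every $\alpha\in(0,1/2)$. The series \eqref{noise} converges uniformly almost surely, and $\E\sup_{t\le T,\,x\in D}|W|\le C\eps$.
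\end{remark}

For $\kappa\ge0$ consider first the linear equation
\begin{equation}\label{lin}
dw+\circ\,dW\cdot\nabla w=(\kappa\Delta w+f)\,dt,\qquad w|_{t=0}=w_0\in L^2(D),
\end{equation}
where $f\in L^2(\Omega\times(0,T);\cH^{-2})$ is progressively measurable. Initial data are always deterministic. As usual for rough noises, the equation is understood in It\^o form.

\begin{definition}\label{defsol}
A progressively measurable process $w\in L^2(\Omega\times(0,T)\times D)$ is a weak solution of \eqref{lin} if for every $\varphi\in\cH^2$ and almost every $(\omega,t)$,
\begin{equation}\label{weak}
\begin{aligned}
(w_t,\varphi)=(w_0,\varphi)&+\int_0^t\Big[\langle f,\varphi\rangle+\big(w,\tfrac12A\varphi-\kappa N\varphi\big)\Big]dt'\\
&+\sum_{j,k}a_j\int_0^t(w,L_{jk}\varphi)\,dB^{jk}.
\end{aligned}
\end{equation}
\end{definition}

The right-hand side defines a version of $w$ that is continuous in $\cH^{-2}$, and we always use this version. If $\kappa=0$, $f=-\dive G$ with $G\in L^2$, and $w$ is bounded, then \eqref{weak} extends to all $\varphi\in C^\infty(\overline D)$, the test functions used in \cite{FNO}; see Remark \ref{testf}.

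Our nonlinear equation, for an unknown $\theta$ with values in $\R^m$, is
\begin{equation}\label{nonlin}
d\theta+\dive F(t,\theta)\,dt+\circ\,dW\cdot\nabla\theta=\kappa\Delta\theta\,dt,\qquad\theta|_{t=0}=\theta_0 .
\end{equation}
A weak solution is a process that solves \eqref{lin} with $f=-\dive F(t,\theta)$. The flux may be nonlocal, and it may lose almost one derivative.

\begin{hypothesis}\label{hypF}
The map $F:[0,T]\times L^2(D;\R^m)\to L^2(D;\R^{m\times d})$ is Borel, and there are $r\in[0,1-2\alpha)$ and $C_F$ such that
$$\|F(t,u)\|\le C_F(1+\|u\|),\qquad\|F(t,u)-F(t,u')\|\le C_F\|u-u'\|_r ,$$
the first bound for $u\in L^2$ and the second for $u,u'\in\cH^r$.
\end{hypothesis}

\section{Regularity in mean}\label{sec:reg}

For an integer $l\ge1$ let $R_l=(4^l+N)^{-1}$. The contribution of the $j$-th scale of the noise to the evolution of $\E(R_lw,w)$ is the quadratic form
$$\cB_{j,l}(w)=\sum_k\|R_l^{1/2}L_{jk}w\|^2+(w,A_jR_lw),$$
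where $L_{jk}w=\dive(\sigma_{jk}w)$. We shall often use that
\begin{equation}\label{Rdiv}
\|R_l^{1/2}\dive G\|\le\|G\| ,
\end{equation}
which is dual to $\|\nabla R_l^{1/2}\varphi\|\le\|\varphi\|$. By \eqref{Rdiv} and Lemma \ref{fields}, $\cB_{j,l}$ is bounded on $L^2(D)$, uniformly in $j$.

Let $w\in L^2(D)$ have zero mean. We write $w=\sum_{n\ge l}u_n$, where $u_l$ is the spectral projection of $w$ on $\{0<N\le4^l\}$, and $u_n$, for $n>l$, is the projection on $\{4^{n-1}<N\le4^n\}$. Set
$$x_n=(NR_lu_n,u_n)^{1/2}.$$

\begin{lemma}\label{onescale}
There is $C_D$ such that for all $j\ge j_0$, $l\ge1$ and all $w\in L^2(D)$ with zero mean,
$$\cB_{j,l}(w)\le-\sum_{l\le n<j}x_n^2+C_D\sum_{n\ge l}2^{-|j-n|/8}x_n^2 .$$
\end{lemma}

\begin{proof}
By continuity we may assume that $w$ is a finite sum of eigenfunctions. Write $R=R_l$, and let $\cB(\cdot,\cdot)$ be the symmetric bilinear form associated with $\cB_{j,l}$. All constants are independent of $j$ and $l$.

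\medskip
{\it Step 1: Size of the blocks.} On the $n$-th block, $4^{n-1}\le4^l+N\le2\cdot4^n$. For finite sums $u$ of nonconstant eigenfunctions, elliptic regularity gives $\|u\|_{H^i}\le C\|N^{i/2}u\|$, $i=1,2,3$. Hence, for all $n\ge l$,
\begin{equation}\label{blocks}
\|\nabla^iu_n\|\le C2^{in}x_n,\qquad\|\nabla^iRu_n\|\le C2^{(i-2)n}x_n,\qquad i=1,2,3 .
\end{equation}
On the blocks with $n>l$ we have $NR\ge1/2$, and so
\begin{equation}\label{blocks2}
\|u_n\|\le Cx_n,\qquad\|Ru_n\|\le C4^{-n}x_n\qquad(n>l).
\end{equation}
From Lemma \ref{fields}(ii), (iii) and \eqref{blocks} we get, for all $n\ge l$,
\begin{equation}\label{layer}
\|E_ju_n\|\le C2^{(n-j)/2}4^nx_n,\qquad\|E_jRu_n\|\le C2^{(n-j)/2}x_n .
\end{equation}

{\it Step 2: Coarse noise.} The commutator Lemma \ref{comm} gives $|\cB(u,u)|\le C4^j\|\nabla Ru\|^2$. By polarization and \eqref{blocks}, for all $n,n'\ge l$,
\begin{equation}\label{coarse}
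|\cB(u_n,u_{n'})|\le C2^{j-n}2^{j-n'}x_nx_{n'} .
\end{equation}

{\it Step 3: Fine noise.} We claim that for $l\le n\le n'$ and $n<j$,
\begin{equation}\label{fine}
\big|\cB(u_n,u_{n'})+\mathbf 1_{n=n'}x_n^2\big|\le C2^{(n-j)/2}x_nx_{n'} .
\end{equation}
Since $A_j=E_j-N$ is symmetric on $\cH^2$ and the blocks are orthogonal, the quantity inside the absolute value equals
\begin{equation}\label{three}
\sum_k\big(R^{1/2}L_{jk}u_n,R^{1/2}L_{jk}u_{n'}\big)+\tfrac12(E_ju_n,Ru_{n'})+\tfrac12(E_jRu_n,u_{n'}).
\end{equation}
By Lemma \ref{fields}(i), \eqref{Rdiv} and \eqref{blocks},
$$\|R^{1/2}L_{jk}u_n\|\le\|\psi_{jk}J_k\nabla u_n\|\le C2^{n-j}x_n .$$
Also $\|R^{1/2}L_{jk}u_{n'}\|\le Cx_{n'}$. If $n'=l$ this is the previous bound, and if $n'>l$ it follows from $\|\sigma_{jk}u_{n'}\|\le Cx_{n'}$. So the sum in \eqref{three} is at most $C2^{n-j}x_nx_{n'}$ in absolute value.

If $n'>l$, the last two terms of \eqref{three} are bounded as claimed by \eqref{layer} and \eqref{blocks2}, because $4^{n-n'}\le1$. If $n'=n=l$, their sum is $((I-Q_j)\nabla Ru_l,\nabla u_l)$. By Lemma \ref{fields} and \eqref{blocks}, its absolute value is at most
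$$C\|\nabla Ru_l\|\,\|\nabla u_l\|_{L^2(\Sigma_j)}\le C\,2^{-l}x_l\cdot2^{(l-j)/2}2^lx_l .$$
This proves \eqref{fine}.

\medskip
{\it Step 4: Conclusion.} For all $l\le n\le n'$ we have
$$\big|\cB(u_n,u_{n'})+\mathbf 1_{n=n'<j}x_n^2\big|\le C2^{-|j-n|/8}2^{-|j-n'|/8}x_nx_{n'} .$$
Indeed, if $j\le n$ this follows from \eqref{coarse}. If $n'<j$ it follows from \eqref{fine}, since $|j-n|\ge|j-n'|$. If $n<j\le n'$, multiply \eqref{coarse} raised to the power $1/4$ by \eqref{fine} raised to the power $3/4$. Summing over $n,n'$, we obtain
$$\cB(w,w)\le-\sum_{l\le n<j}x_n^2+C\Big(\sum_{n\ge l}2^{-|j-n|/8}x_n\Big)^2,$$
and the Cauchy--Schwarz inequality concludes the proof.
\end{proof}

The next theorem says that, in mean square, the noise acts like the dissipation $N^{1-\alpha}$. No regularity of $w$ is assumed.

\begin{theorem}\label{reg}
Assume Hypothesis \ref{hypW} and let $\alpha<s<1-\alpha$. Let $\kappa\ge0$, and let $w$ be a weak solution of \eqref{lin} with $f\in L^2(\Omega\times(0,T);\cH^{\alpha-s-1})$ and $\langle f,1\rangle=0$. Then for all $t\in[0,T]$,
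\begin{equation}\label{regest}
\E\|w_t\|_{-s}^2+\E\int_0^t\|w\|_{1-\alpha-s}^2\,dt'\le C\Big(\|w_0\|_{-s}^2+\E\int_0^t\|f\|_{\alpha-s-1}^2\,dt'\Big),
\end{equation}
where $C$ depends only on $D$, $T$, $s$ and the noise.
\end{theorem}

\begin{proof}
The mean of $w$ is conserved, and constants solve the homogeneous equation. We may therefore assume that $w$ has zero mean.

\medskip
{\it Step 1: Energy identity.} Let $\varphi_i$ be an orthonormal basis of eigenfunctions of $N$, with eigenvalues $\lambda_i$. Apply It\^o's formula to $(w_t,\varphi_i)^2$, take expectations, divide by $4^l+\lambda_i$ and sum over $i$. The operators $AR_l$ and $NR_l$ are bounded on $L^2$, so dominated convergence gives
$$\E(R_lw_t,w_t)=(R_lw_0,w_0)+\E\int_0^t\Big[2\langle f,R_lw\rangle-2\kappa(NR_lw,w)+\sum_ja_j^2\cB_{j,l}(w)\Big]dt' .$$
The term containing $\kappa$ is nonpositive, and we drop it.

\medskip
{\it Step 2: One level.} Let $l\ge l_0$. By Lemma \ref{onescale} and Hypothesis \ref{hypW},
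$$\sum_ja_j^2\cB_{j,l}(w)\le-\frac12\sum_{n\ge l}\tau_nx_n^2\le-2c_1\|N^{1/2}R_l^{(1+\alpha)/2}w\|^2$$
for some $c_1>0$ independent of $l$. In the last step we used $4^l+N\ge4^{n-1}$ on the $n$-th block. Moreover,
$$2\langle f,R_lw\rangle\le c_1\|N^{1/2}R_l^{(1+\alpha)/2}w\|^2+c_1^{-1}\|N^{-1/2}R_l^{(1-\alpha)/2}f\|^2 .$$
Hence
\begin{equation}\label{level}
\begin{aligned}
\E\|R_l^{1/2}w_t\|^2&+c_1\E\int_0^t\|N^{1/2}R_l^{(1+\alpha)/2}w\|^2dt'\\
&\le\|R_l^{1/2}w_0\|^2+c_1^{-1}\E\int_0^t\|N^{-1/2}R_l^{(1-\alpha)/2}f\|^2dt' .
\end{aligned}
\end{equation}

{\it Step 3: Summation.} For $\beta>1-s>0$, splitting the sum at $4^l\approx\lambda$ shows that
$$\sum_{l\ge l_0}4^{(1-s)l}(4^l+\lambda)^{-\beta}\asymp(1+\lambda)^{1-s-\beta},\qquad\lambda\ge0 .$$
Multiply \eqref{level} by $4^{(1-s)l}$, sum over $l\ge l_0$, and use this relation with $\beta=1$, $1+\alpha$ and $1-\alpha$. The last choice is allowed because $s>\alpha$. Since $N$ and $1+N$ are comparable on functions of zero mean, we obtain \eqref{regest}.
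\end{proof}

For $M\ge1$ we write $[w]_{M,r}^2=\E\int_0^Te^{-Mt}\|w_t\|_r^2\,dt$.

\begin{corollary}\label{weighted}
In the setting of Theorem \ref{reg}, let $0\le r<1-\alpha-s$ and $\vartheta=\frac{1-\alpha-s-r}{1-\alpha}$. Then
\begin{equation}\label{west}
[w]_{M,r}^2\le CM^{-\vartheta}\big(\|w_0\|_{-s}^2+[f]_{M,\alpha-s-1}^2\big),
\end{equation}
with $C$ independent of $M$ and $\kappa$.
\end{corollary}

\begin{proof}
Integrate \eqref{regest} against the probability measure $Me^{-Mt}dt+e^{-MT}\delta_T$ on $[0,T]$, which gives mass $e^{-Mt'}$ to $[t',T]$. This bounds $M[w]_{M,-s}^2+[w]_{M,1-\alpha-s}^2$ by $C$ times the bracket in \eqref{west}. By interpolation and Young's inequality, $\|w\|_r^2\le M^{-\vartheta}(M\|w\|_{-s}^2+\|w\|_{1-\alpha-s}^2)$.
\end{proof}

\section{Existence of weak solutions}\label{sec:ex}

In this section and the next we assume Hypotheses \ref{hypW} and \ref{hypF}, and we fix $s$ with $\alpha<s<1-\alpha-r$.

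\begin{theorem}\label{exist}
For every $\theta_0\in L^2(D;\R^m)$ and $\kappa\in[0,1]$, equation \eqref{nonlin} has a weak solution $\theta^\kappa$ adapted to the filtration of the $B^{jk}$. For $\kappa>0$ it is a variational solution in $L^2(\Omega\times(0,T);H^1(D))$. Uniformly in $\kappa$,
\begin{equation}\label{apriori}
\E\int_0^T\big(\|\theta^\kappa\|_r^2+\kappa^2\|\nabla\theta^\kappa\|^2\big)dt\le C(1+\|\theta_0\|^2),
\end{equation}
where the second term is absent for $\kappa=0$.
\end{theorem}

\begin{proof}
We work with the augmented filtration of the $B^{jk}$.

\medskip
{\it Step 1: The linear equation.} Let $f=-\dive G$, with $G\in L^2(\Omega\times(0,T)\times D)$ progressively measurable. Put $Q=\sum_ja_j^2Q_j$, a bounded matrix field. On the triple $H^1(D)\subset L^2(D)\subset\cH^{-1}$, the drift operator of \eqref{lin} is given by the form $-((\kappa I+\frac12Q)\nabla u,\nabla\varphi)$. The noise operator has squared Hilbert--Schmidt norm $(Q\nabla u,\nabla u)$. For $\kappa>0$ the equation is thus coercive, and \cite[Theorem 4.2.4]{LR} provides a variational solution. It is a weak solution, and
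\begin{equation}\label{energy}
\E\|w_T\|^2+2\kappa\,\E\int_0^T\|\nabla w\|^2dt=\|w_0\|^2+2\,\E\int_0^T(G,\nabla w)\,dt .
\end{equation}
By Theorem \ref{reg} these solutions are bounded in $L^2(\Omega\times(0,T)\times D)$, uniformly in $\kappa$. Every term of \eqref{weak} that involves $w$ is a bounded linear map from the progressively measurable processes of this space to $L^2(\Omega\times(0,T))$. A weak limit point as $\kappa\to0$ therefore solves \eqref{lin} with $\kappa=0$. For each $\kappa\ge0$ the weak solution is unique, again by Theorem \ref{reg}.

\medskip
{\it Step 2: Fixed point.} For a progressively measurable $\theta$ with $[\theta]_{M,r}<\infty$, let $\Gamma\theta$ solve \eqref{lin} with datum $\theta_0$ and $f=-\dive F(t,\theta)$. Since $\|\dive G\|_{\alpha-s-1}\le\|G\|$, Corollary \ref{weighted} gives
$$[\Gamma\theta-\Gamma\theta']_{M,r}^2\le CM^{-\vartheta}[\theta-\theta']_{M,r}^2,\qquad[\Gamma0]_{M,r}^2\le C(1+\|\theta_0\|^2).$$
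For large $M$, independent of $\kappa$, the map $\Gamma$ is a contraction. Its fixed point $\theta^\kappa$ is a weak solution and satisfies the first bound in \eqref{apriori}. For $\kappa>0$, \eqref{energy} and Young's inequality give $\kappa^2\E\int_0^T\|\nabla\theta^\kappa\|^2\le\kappa\|\theta_0\|^2+\E\int_0^T\|F(t,\theta^\kappa)\|^2$, which is the second bound.
\end{proof}

\section{Uniqueness}\label{sec:un}

\begin{theorem}\label{uniq}
Let $\theta,\theta'$ be weak solutions of \eqref{nonlin} with $\kappa=0$ and data $\theta_0,\theta_0'$, defined on the same filtered space and driven by the same noise.
\begin{enumerate}
\item[(i)] $\theta\in L^2(\Omega\times(0,T);\cH^{r'})$ for every $r'<1-2\alpha$.
\item[(ii)] We have
\begin{equation}\label{stab}
\sup_{t\le T}\E\|\theta_t-\theta_t'\|_{-s}^2+\E\int_0^T\|\theta-\theta'\|_{1-\alpha-s}^2\,dt\le C\|\theta_0-\theta_0'\|_{-s}^2 .
\end{equation}
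In particular pathwise uniqueness holds, and $\theta$ is the solution of Theorem \ref{exist}.
\item[(iii)] If $\theta'$ is replaced by the solution $\theta^\kappa$ with datum $\theta_0$, the left-hand side of \eqref{stab} is at most $C(1+\|\theta_0\|^2)\kappa^{2(s-\alpha)}$.
\end{enumerate}
\end{theorem}

\begin{proof}
{\it Step 1: Regularity.} Since $F(t,\theta)\in L^2(\Omega\times(0,T)\times D)$, Theorem \ref{reg} applies to $\theta$ with any exponent in $(\alpha,1-\alpha)$. This gives (i).

\medskip
{\it Step 2: Stability.} The difference $w=\theta-\theta'$ solves \eqref{lin} with $\kappa=0$ and $f=-\dive(F(t,\theta)-F(t,\theta'))$, so that $\|f\|_{\alpha-s-1}\le C_F\|w\|_r$. By (i), $[w]_{M,r}$ is finite. For large $M$ the term with $f$ in \eqref{west} can therefore be absorbed, and $\E\int_0^T\|w\|_r^2\le C\|w_0\|_{-s}^2$. Inserting this into \eqref{regest} proves (ii).

\medskip
{\it Step 3: Vanishing diffusion.} The difference $\theta^\kappa-\theta$ solves an equation of the same form, with zero datum and the additional force $-\kappa N\theta^\kappa$. By interpolation,
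$$\|\kappa N\theta^\kappa\|_{\alpha-s-1}\le\kappa\|\theta^\kappa\|_{1-(s-\alpha)}\le\kappa^{s-\alpha}\big(\|\theta^\kappa\|+\kappa\|\theta^\kappa\|_1\big).$$
Now use \eqref{apriori} and repeat Step 2.
\end{proof}

\section{Application to the Muskat problem}\label{sec:mus}

We treat \eqref{smuskat} and its usual variants together. The unknowns are $\theta=(\theta^1,\dots,\theta^m)$, with values in $[0,1]^m$, and the velocity $v$:
\begin{equation}\label{system}
\left\{\begin{aligned}
&d\theta^i+\dive\big(f_i(\theta^i)v+b_i(t,x,\theta)\big)dt+\circ\,dW\cdot\nabla\theta^i=0,\qquad i=1,\dots,m,\\
&H(t,x,\theta)\,v=-\nabla p+g(t,x,\theta),\qquad\dive v=0,\qquad v\cdot\mathbf n|_{\partial D}=0 .
\end{aligned}\right.
\end{equation}

\begin{hypothesis}\label{hypM}
The symmetric matrix $H$ and the vectors $g$, $b_i$ are bounded, Borel, and Lipschitz in $\theta\in[0,1]^m$ uniformly in $(t,x)$. The functions $f_i:[0,1]\to\R$ are Lipschitz. Moreover $h_0I\le H\le h_1I$ with $h_0>0$, and $b_i(t,x,\theta)=0$ whenever $\theta^i\in\{0,1\}$.
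\end{hypothesis}

The Muskat problem is the case $m=1$, $f_1(\theta)=\theta$, $b_1=0$, $H=\mu(\theta)K^{-1}$, $g=\rho(\theta)\mathbf g$. Transported densities and viscosities, as in \cite{FNO}, correspond to $m=2$ after an affine change of unknowns. For the Buckley--Leverett system, let $\lambda_w,\lambda_o\ge0$ be Lipschitz mobilities with $\lambda_w(0)=\lambda_o(1)=0$ and $\lambda=\lambda_w+\lambda_o>0$, and take
$$f_1=\frac{\lambda_w}{\lambda},\qquad H=(\lambda K)^{-1},\qquad g=\frac{\lambda_w\rho_w+\lambda_o\rho_o}{\lambda}\,\mathbf g,\qquad b_1=\frac{\lambda_w\lambda_o}{\lambda}(\rho_w-\rho_o)K\mathbf g .$$

Let $V$ be the orthogonal complement of $\nabla H^1(D)$ in $L^2(D;\R^d)$, that is, the space of divergence free fields tangent to the boundary. Given measurable $H(x)$ with $h_0I\le H\le h_1I$ and bounded $g(x)$, the Lax--Milgram lemma gives a unique $v\in V$ with $Hv-g\perp V$. We call it the \emph{Darcy velocity} of $(H,g)$.

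\begin{definition}
A weak solution of \eqref{system} is a pair $(\theta,v)$ such that $\theta$ takes values in $[0,1]^m$, $v$ is the Darcy velocity of $(H(t,\cdot,\theta),g(t,\cdot,\theta))$ for almost every $(\omega,t)$, and the first line of \eqref{system} holds in the sense of Definition \ref{defsol}.
\end{definition}

The following lemma also holds on the torus $\T^d$, with the same proof.

\begin{lemma}\label{darcy}
There is $\gamma\in(0,1)$, depending only on $D$ and $h_1/h_0$, such that for every $r\in(1-\gamma,1)$ the Darcy velocity of $(H,g)$ satisfies
\begin{equation}\label{mult}
\|uv\|\le C\|g\|_{L^\infty}\|u\|_r,\qquad u\in\cH^r,
\end{equation}
with $C=C(D,h_0,h_1,r)$. If $v'$ is the Darcy velocity of $(H',g')$, then
\begin{equation}\label{dv}
h_0\|v-v'\|\le\|g-g'\|+\|(H-H')v'\| .
\end{equation}
\end{lemma}

\begin{proof}
The field $H(v-v')-(g-g')+(H-H')v'$ is orthogonal to $V$. Testing it against $v-v'$ gives \eqref{dv}.

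For \eqref{mult} we may assume $\|g\|_{L^\infty}\le1$. Write $Hv=g-\nabla p$ with $p$ of zero mean. Then $\|p\|_{H^1}\le C$, and $(H^{-1}(\nabla p-g),\nabla\varphi)=0$ for all $\varphi\in H^1(D)$. After flattening the boundary and reflecting evenly, this is locally a uniformly elliptic equation in divergence form, whose right-hand side is the divergence of a bounded field. The De Giorgi--Nash theorem \cite[Theorem 8.24]{GT} gives $\|p\|_{C^\gamma(\overline D)}\le C$, with $\gamma$ as in the statement.

Let $u\in C^\infty(\overline D)$, $0<\ell\le1$, and let $\eta$ be smooth and supported in a ball of radius $\ell$ that contains a point $x_0\in\overline D$. Since $v$ is orthogonal to the gradient of $(p-p(x_0))\eta^2u^2$,
$$\int_D\eta^2u^2\,Hv\cdot v=\int_D\eta^2u^2\,g\cdot v+2\int_D(p-p(x_0))\,\eta u\,v\cdot\nabla(\eta u).$$
Therefore $\|\eta uv\|\le C(\|\eta u\|+\ell^\gamma\|\nabla(\eta u)\|)$. Square this and sum over a family of such functions with $\sum\eta^2=1$ and $\sum|\nabla\eta|^2\le C\ell^{-2}$ on $D$. We get
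$$\|uv\|\le C\big(\ell^{\gamma-1}\|u\|+\ell^\gamma\|\nabla u\|\big).$$
For $u\in\cH^r$, apply this with $\ell=2^{-n}$ to the projection $P_nu$ on $\{4^n\le1+N<4^{n+1}\}$. By Fatou's lemma and the Cauchy--Schwarz inequality,
$$\|uv\|\le C\sum_{n\ge0}2^{(1-\gamma)n}\|P_nu\|\le C\|u\|_r .\qedhere$$
\end{proof}

We can now prove our main result.

\begin{theorem}\label{main}
Assume Hypothesis \ref{hypM}, and let the noise satisfy Hypothesis \ref{hypW} with $2\alpha<\gamma$. Let $\theta_0:D\to[0,1]^m$ be measurable.
\begin{enumerate}
\item[(i)] System \eqref{system} has a weak solution $(\theta,v)$ on $[0,T]$, adapted to the filtration of the noise. It is pathwise unique among all weak solutions, on any filtered space.
\item[(ii)] For $\alpha<s<\gamma-\alpha$, two solutions satisfy
$$\sup_{t\le T}\E\|\theta_t-\theta'_t\|_{-s}^2+\E\int_0^T\big(\|\theta-\theta'\|^2+\|v-v'\|^2\big)dt\le C\|\theta_0-\theta_0'\|_{-s}^2 .$$
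\item[(iii)] $\theta\in L^2(\Omega\times(0,T);H^{r'}(D))$ for all $0\le r'<1-2\alpha$. The solutions $\theta^\kappa$ with added diffusion $\kappa\Delta$ converge to $\theta$ in $L^2(\Omega\times(0,T)\times D)$ at the rate $\kappa^{s-\alpha}$.
\end{enumerate}
In particular, for every $\eps>0$, the noise with $a_j=\eps j^{-2}$ makes \eqref{system} globally well posed for all coefficients satisfying Hypothesis \ref{hypM}, and then $\theta\in L^2(\Omega\times(0,T);H^{r'}(D))$ for all $r'<1$.
\end{theorem}

\begin{proof}
Given $s\in(\alpha,\gamma-\alpha)$, choose $r$ with $1-\gamma<r<1-\alpha-s$. Then $r<1-2\alpha$.

\medskip
{\it Step 1: The flux.} Let $\Pi$ be the componentwise projection of $\R^m$ onto $[0,1]^m$. For $u\in L^2(D;\R^m)$ let $v(t,u)$ be the Darcy velocity of $(H(t,\cdot,\Pi u),g(t,\cdot,\Pi u))$. It is Borel in $(t,u)$, as a limit of Galerkin approximations. Set
$$F_i(t,u)=f_i(\Pi u^i)\,v(t,u)+b_i(t,\cdot,\Pi u).$$
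This flux is bounded in $L^2(D)$. Write $v=v(t,u)$ and $v'=v(t,u')$. Since $|\Pi u-\Pi u'|\le|u-u'|$ pointwise, Lemma \ref{darcy} gives
\begin{equation}\label{vlip}
\|v-v'\|\le C\big(\|u-u'\|+\|\,|u-u'|\,v'\|\big)\le C\|u-u'\|_r .
\end{equation}
Furthermore,
$$|F_i(t,u)-F_i(t,u')|\le C\big(|v-v'|+|u-u'|\,|v'|+|u-u'|\big).$$
By \eqref{vlip} and \eqref{mult}, Hypothesis \ref{hypF} holds. Theorems \ref{exist} and \ref{uniq} thus provide solutions $\theta^\kappa$ and $\theta=\theta^0$ of \eqref{nonlin}.

\medskip
{\it Step 2: Maximum principle.} Let $\kappa>0$ and let $z$ be the $i$-th component of $\theta^\kappa$. Take a convex $\beta\in C^2(\R)$, with $\beta''$ bounded, that vanishes exactly on $[0,1]$. We apply It\^o's formula to $\int_D\beta(z)$. For a variational solution this is justified by applying it to $e^{-\eta N}z$ and letting $\eta\to0$. The two terms containing $Q$ cancel, and
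$$\E\int_D\beta(z_t)=\E\int_0^t\!\!\int_D\beta''(z)\big(F_i(t',\theta^\kappa)\cdot\nabla z-\kappa|\nabla z|^2\big).$$
Where $\beta''(z)\ne0$ we have $\Pi z\in\{0,1\}$, so $b_i$ vanishes. The remaining part of the flux gives $(v,\nabla\Psi(z))$, with $\Psi'(y)=\beta''(y)f_i(\Pi y)$. This is zero because $v\in V$ and $\Psi(z)\in H^1(D)$. Hence $\theta^\kappa\in[0,1]^m$ almost everywhere. By Theorem \ref{uniq}(iii) the same is true of $\theta$, and so $(\theta,v(t,\theta))$ solves \eqref{system}.

\medskip
{\it Step 3: Conclusion.} Every weak solution of \eqref{system} is a weak solution of \eqref{nonlin} with this flux. Uniqueness, (ii) and (iii) follow from Theorem \ref{uniq} and \eqref{vlip}. The last assertion follows from Remark \ref{examples}(b).
\end{proof}

\begin{remark}
A function of $H^{1/2}(D)$ with values in $\{0,1\}$ is constant \cite{Br}. Let $m=1$, $\alpha<1/4$, and let the mean of $\theta_0$ lie in $(0,1)$. Then (iii) shows that $\theta_t$ takes intermediate values on a set of positive measure, for almost every $(\omega,t)$. An initial interface is thus replaced at once by a mixing zone, and this zone is uniquely determined by the noise.
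\end{remark}

\begin{remark}
Theorem \ref{main} remains true if $H$ and $g$ are replaced in Darcy's law by their expectations, as in \cite{FNO}. Then $v$ is deterministic, and Lemma \ref{darcy} gives $\|v-v'\|\le C\,\E\|\theta-\theta'\|_r$. So the bounds of Hypothesis \ref{hypF} hold in mean square, which is the only form in which they were used.
\end{remark}

\section{The Stochastic Muskat Problem with constant noise}\label{sec:const}

We turn to the problem posed in \cite[Section 5]{FNO}. Let $B$ be a $d$-dimensional Brownian motion and let $\eps>0$. As in \cite{FNO}, we use the augmented filtration of $B$. One looks for bounded progressively measurable processes $\rho,\nu$ and a deterministic $v\in L^2(0,T;V)$ with the following two properties. First, $u=\rho$ and $u=\nu$ satisfy
\begin{equation}\label{ctr}
(u_t,\varphi)=(u_0,\varphi)+\int_0^t(u,v\cdot\nabla\varphi)\,dt'+\eps\int_0^t(u,\nabla\varphi)\circ dB
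\end{equation}
for all $\varphi\in C^\infty(\overline D)$. Second, for almost every $t$, $v$ is the Darcy velocity of
\begin{equation}\label{cdarcy}
H=\E\,h(t,x,\rho\nu),\qquad g=\E[\rho]\,\mathbf g(t,x).
\end{equation}
In a bounded domain this formulation is overdetermined, because the noise pushes the fluid through the wall.

\begin{proposition}\label{nonexist}
If $D\subset\R^d$ is bounded and $\int_D\rho_0\neq0$, then \eqref{ctr} has no bounded solution with datum $\rho_0$, for any $v\in L^2(0,T;V)$.
\end{proposition}

\begin{proof}
Taking $\varphi=1$ shows that $\int_D\rho_t=\int_D\rho_0$. Taking $\varphi=x_1$ then gives
$$\eps B^1_t\int_D\rho_0=\int_Dx_1(\rho_t-\rho_0)-\int_0^t\!\!\int_D\rho\,v^1 .$$
The right-hand side is a bounded random variable for almost every $t$, while the left-hand side is a nondegenerate Gaussian one.
\end{proof}

This is why the noise \eqref{noise} is adapted to the boundary. Without walls, the problem of \cite{FNO} has a positive answer.

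\begin{theorem}\label{periodic}
Let $D=\T^d$, $d\ge2$, and $\mathbf g\in L^\infty((0,T)\times\T^d)$. Let $h(t,x,\xi)$ be Borel with values in $[h_0,h_1]$, $h_0>0$, and Lipschitz in $\xi$ uniformly in $(t,x)$. Then for all $\rho_0,\nu_0\in L^\infty(\T^d)$, problem \eqref{ctr}--\eqref{cdarcy} has exactly one solution. For every bounded Borel function $\Phi$, the process $\Phi(\rho,\nu)$ solves \eqref{ctr} with datum $\Phi(\rho_0,\nu_0)$. If $(\rho_0,\nu_0)$ takes only two values, then $(\rho,\nu)$ takes only these two values.
\end{theorem}

\begin{proof}
Put $\kappa=\eps^2/2$ and fix $r\in(1-\gamma,1)$. For $\Lambda\ge0$ let $\cV_\Lambda$ be the set of $v\in L^2(0,T;V)$ such that, for almost every $t$, $\|uv_t\|\le\Lambda\|u\|_r$ for all $u\in\cH^r$. By Fatou's lemma it is closed in $L^2(0,T;V)$.

\medskip
{\it Step 1: Existence for the linear equation.} Let $v\in\cV_\Lambda$, and let $v^n$ be its mollifications in space. They belong to $\cV_\Lambda$ by Minkowski's inequality and translation invariance. Let $u^n$ be the composition of $u_0$ with the inverse of the measure preserving flow of $dX=v^n\,dt+\eps\,dB$. It solves \eqref{ctr} with drift $v^n$.

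Suppose first that $u_0$ is smooth. Following \cite{BFGM} (see \cite{KSS} for form-bounded drifts), consider $Y_{ij}=\E[\partial_iu^n\partial_ju^n]$. With summation over $k$, it solves
$$\partial_tY_{ij}+v^n\cdot\nabla Y_{ij}+\partial_iv^n_k\,Y_{kj}+\partial_jv^n_k\,Y_{ik}=\kappa\Delta Y_{ij}.$$
Multiply by $Y_{ij}$ and integrate by parts. Since $r<1$,
$$\frac12\frac d{dt}\|Y\|^2+\kappa\|\nabla Y\|^2\le C\|\,|v^n|\,Y\|\,\|\nabla Y\|\le C\Lambda\|Y\|_r\|\nabla Y\|\le\kappa\|\nabla Y\|^2+C\|Y\|^2 .$$
Hence $\E\|\nabla u^n_t\|^2=\int{\rm tr}\,Y$ is bounded uniformly in $n$ and $t$. Almost surely,
$$\frac d{dt}\|u^n-u^{n'}\|^2=-2\big(u^n-u^{n'},(v^n-v^{n'})\cdot\nabla u^{n'}\big)\le4\|u_0\|_{L^\infty}\|v^n-v^{n'}\|\,\|\nabla u^{n'}\| .$$
So $u^n$ converges strongly in $C([0,T];L^2(\Omega\times\T^d))$.

The maps $u_0\mapsto u^n_t$ are linear $L^2$ isometries, so the convergence extends to all $u_0\in L^\infty$. The limit $S^vu_0$ solves \eqref{ctr} and is bounded by $\|u_0\|_{L^\infty}$. Strong convergence gives
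\begin{equation}\label{ren}
\Phi(S^vu_0,S^vu_0')=S^v\Phi(u_0,u_0')
\end{equation}
for continuous $\Phi$. Since $S^v$ is an isometry at each time, the monotone class theorem extends \eqref{ren} to bounded Borel $\Phi$.

\medskip
{\it Step 2: Uniqueness for the linear equation.} Here we use the stochastic exponentials of \cite{FNO}. Let $u$ be a bounded solution of \eqref{ctr}, and let $Z=\exp(\int_0^Tq\cdot dB-\frac12\int_0^T|q|^2dt)$ with $q$ bounded and deterministic. By the It\^o form of \eqref{ctr} and \cite[Lemma A.4]{FNO}, the bounded function $U=\E[uZ]$ is a distributional solution of
\begin{equation}\label{para}
\partial_tU+\dive\big((v+\eps q)U\big)=\kappa\Delta U,\qquad U|_{t=0}=u_0 .
\end{equation}
As $(v+\eps q)U\in L^2((0,T)\times\T^d)$, the theory of the heat equation gives $U\in L^2(0,T;H^1)$ and $\partial_tU\in L^2(0,T;H^{-1})$. The drift term drops out of the energy identity, because $U^2\in H^1$. So $u_0=0$ implies $U=0$. The variables $Z$ span a dense subspace of $L^2(\Omega)$, and thus $u=0$. Therefore $S^vu_0$ is the only bounded solution.

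\medskip
{\it Step 3: Dependence on the drift.} Let $v,v'\in\cV_\Lambda$ and $w=\E S^vu_0-\E S^{v'}u_0$. Subtracting the equations \eqref{para} with $q=0$, we get
$$\frac d{dt}\|w\|^2+\kappa\|\nabla w\|^2\le\kappa^{-1}\|u_0\|_{L^\infty}^2\|v-v'\|^2,\qquad w_0=0 .$$
Multiply by $e^{-Mt}$, integrate, and use $\|w\|_r^2\le M^{r-1}(M\|w\|^2+\|w\|_1^2)$. This yields
\begin{equation}\label{drift}
[w]_{M,r}^2\le CM^{r-1}\|u_0\|_{L^\infty}^2\,[v-v']_{M,0}^2 .
\end{equation}

{\it Step 4: Fixed point.} Let $\Lambda$ be the constant that \eqref{mult} gives when $|g|\le\|\rho_0\|_{L^\infty}\|\mathbf g\|_{L^\infty}$. For $v\in\cV_\Lambda$, let $\Gamma v\in\cV_\Lambda$ be the Darcy velocity of the coefficients $(H^v,g^v)$ defined by \eqref{cdarcy} with $\rho=S^v\rho_0$ and $\nu=S^v\nu_0$. Let $\xi_0=\|\rho_0\nu_0\|_{L^\infty}$. By \eqref{ren},
$$H^v=h(t,x,-\xi_0)+\int_{-\xi_0}^{\xi_0}\partial_\xi h(t,x,\xi)\;\E S^v\mathbf 1_{\{\rho_0\nu_0>\xi\}}\,d\xi .$$
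Let $w^\xi$ and $\bar w$ be the differences of Step 3 for the data $\mathbf 1_{\{\rho_0\nu_0>\xi\}}$ and $\rho_0$. Then $|H^v-H^{v'}|\le C\int_{-\xi_0}^{\xi_0}|w^\xi|\,d\xi$, and Lemma \ref{darcy} gives
$$\|\Gamma v-\Gamma v'\|\le C\|\bar w\|+C\int_{-\xi_0}^{\xi_0}\|w^\xi\|_r\,d\xi .$$
By \eqref{drift}, $\Gamma$ is a contraction of $\cV_\Lambda$ for the norm $[\,\cdot\,]_{M,0}$ when $M$ is large. Its fixed point gives a solution.

Conversely, let $(\rho,\nu,v)$ be any solution. By Lemma \ref{darcy}, $v\in\cV_{\Lambda'}$ for some $\Lambda'$. By Steps 1 and 2, $\rho=S^v\rho_0$ and $\nu=S^v\nu_0$. In particular $|\rho|\le\|\rho_0\|_{L^\infty}$, so $v\in\cV_\Lambda$ and $v=\Gamma v$. This proves uniqueness. The last two assertions follow from \eqref{ren}, the second one by taking for $\Phi$ the indicator of the set of the two values.
\end{proof}

\appendix
\section{Appendix}

\begin{proof}[Proof of Lemma \ref{fields}]
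(i) The bounds follow from the definition, since $\delta$ is smooth where $\chi(2^j\delta)$ is not locally constant. As $J_k$ is constant and antisymmetric, $\dive(J_k\nabla u)=0$. Hence $J_k\nabla\psi_{jk}\cdot\nabla u=-\nabla\psi_{jk}\cdot J_k\nabla u=-\dive(\psi_{jk}J_k\nabla u)$.

\smallskip
(ii) Write $\chi$ and $\chi'$ for $\chi(2^j\delta)$ and $\chi'(2^j\delta)$. In the sum over $e\in\{\cos,\sin\}$ the mixed terms cancel, and
$$(d-1)\sum_e\nabla\psi_{jk}\otimes\nabla\psi_{jk}=\chi^2\,\mathbf e_i\otimes\mathbf e_i+(\chi')^2\,\nabla\delta\otimes\nabla\delta .$$
Now $J_k\mathbf e_i=\mathbf e_{i'}$, and $\sum_{i\ne i'}J_k\xi\otimes J_k\xi=2(|\xi|^2I-\xi\otimes\xi)$. Therefore
$$Q_j=\chi^2I+\frac{2(\chi')^2}{d-1}\,(I-\nabla\delta\otimes\nabla\delta),$$
which equals $I$ outside $\Sigma_j$. Since $|\nabla\delta|=1$ and $(\nabla\delta\cdot\nabla)\nabla\delta=0$ in $\Sigma_j$,
$$\dive Q_j=\Big(2^{j+1}\chi\chi'-\frac{2(\chi')^2}{d-1}\,\Delta\delta\Big)\nabla\delta .$$
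The essential point is that this vector is normal to the boundary. It follows that
$$|E_ju|=|(Q_j-I):\nabla^2u+\dive Q_j\cdot\nabla u|\le C\,\mathbf 1_{\Sigma_j}\big(|\nabla^2u|+2^j|\nabla\delta\cdot\nabla u|\big).$$
For $u\in\cH^2$ the function $y=\nabla\delta\cdot\nabla u$ has zero trace on $\partial D$. Poincar\'e's inequality along the normals gives $2^j\|y\|_{L^2(\Sigma_j)}\le C\|\nabla y\|_{L^2(\Sigma_j)}$, and (ii) follows.

\smallskip
(iii) The trace inequality $\int_{\{\delta=\ell\}}h^2\le C\|h\|\,\|h\|_{H^1}$ holds uniformly for $0<\ell<2^{1-j_0}$. Integrate it over $\ell<2^{1-j}$ and use $\|h\|\,\|h\|_{H^1}\le2^n(\|h\|+2^{-n}\|\nabla h\|)^2$.
\end{proof}

\begin{lemma}\label{comm}
If $u$ is a finite sum of eigenfunctions of $N$, then $|\cB_{j,l}(u)|\le C4^j\|\nabla R_lu\|^2$, with $C$ independent of $j$ and $l$.
\end{lemma}

\begin{proof}
Fix $k$ and write $\sigma=\sigma_{jk}$, $L=L_{jk}$, $R=R_l$, $U=Ru$ and $S=\nabla\sigma+(\nabla\sigma)^{\mathsf T}$. Since $\dive\sigma=0$,
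$$Z:=NLU-LNU=-\dive(S\nabla U).$$
The functions $LU$ and $Z$ belong to $C_c^\infty(D)$, so no boundary terms appear below. From $Lu=R^{-1}LU-Z$ we get
\begin{align*}
\|R^{1/2}Lu\|^2&=(R^{-1}LU,LU)-2(Z,LU)+\|R^{1/2}Z\|^2,\\
(u,L^2U)=-(Lu,LU)&=-(R^{-1}LU,LU)+(Z,LU).
\end{align*}
The contribution of $k$ to $\cB_{j,l}(u)$ is the sum of these two lines, namely $\|R^{1/2}Z\|^2-(Z,LU)$. By \eqref{Rdiv}, $\|R^{1/2}Z\|\le\|S\nabla U\|$. With summation over repeated indices, the symmetry of $S$ and $\dive\sigma=0$ give
$$(Z,LU)=\int_DS\nabla U\cdot\nabla(\sigma\cdot\nabla U)=\int_DS_{ab}\,\partial_a\sigma^c\,\partial_bU\,\partial_cU-\frac12\int_D(\sigma\cdot\nabla S_{ab})\,\partial_aU\,\partial_bU .$$
By Lemma \ref{fields}(i), each of these terms is bounded by $C4^j\|\nabla U\|^2$.
\end{proof}

\begin{remark}\label{testf}
We justify the claim made after Definition \ref{defsol}. Let $\varphi\in C^\infty(\overline D)$. The formulas for $Q_j$ and $\dive Q_j$ give $\|A_j\varphi\|_{L^1}\le C$, so $A\varphi\in L^1(D)$. Take $\zeta\in C_c^\infty(-1,1)$ with $\zeta(y)=y$ near $0$, and for small $\eta>0$ put $\varphi_\eta=\eta\,\zeta(\delta/\eta)\,\nabla\delta\cdot\nabla\varphi$. Then $\varphi-\varphi_\eta\in\cH^2$, and $\varphi_\eta\to0$ in $H^1(D)$. Moreover $\|A_j\varphi_\eta\|_{L^1}\le C$ uniformly, and $A_j\varphi_\eta=0$ once $\eta<2^{-j}$. Hence $A\varphi_\eta\to0$ in $L^1(D)$, and for bounded $w$ we may pass to the limit in \eqref{weak}.
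\end{remark}

\end{document}
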